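\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cI}{\mathcal I}
\newcommand{\je}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fd}{\dim^\star}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Free entropy dimension and planar algebras}
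\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study traces on the graded algebras of a subfactor planar algebra $\cP$ by means of a non-microstates free entropy dimension. If this dimension is maximal, as it is when the free entropy is finite, then the associated tower consists of full prime factors and has standard invariant $\cP$. The depth of $\cP$ is arbitrary, and no smaller lower bound on the dimension suffices. For factors, dimension greater than one already excludes property $\Gamma$, tensor product decompositions and property (T); this applies also to ordinary tuples of operators. We obtain the standard invariant in the singly-cabled setting as well.
\end{abstract}

\maketitle

\section*{Introduction}

Guionnet, Jones and Shlyakhtenko \cite{gjs1,gjs2} attached to a subfactor planar algebra $\cP=(P_k)$ of modulus $\delta>1$ a tower of graded algebras $Gr_k$. They found a trace for which the completions $M_k$ form a Jones tower with standard invariant $\cP$. There are many other traces, such as the free Gibbs states of \cite{gjsz,nelson}, and one would like to know which of them share this property.

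Curran, Dabrowski and Shlyakhtenko \cite{cds} set up a differential calculus on pairs of strings and proved that finite free Fisher information is sufficient. They excluded property $\Gamma$ when, in addition, $\cP$ has finite depth or the conjugate variable is a polynomial, and they obtained primeness in the second case.

In this paper we replace Fisher information by a free entropy dimension $\fd(\tau)\in[0,\delta^2]$. Finite Fisher information implies finite free entropy, which implies $\fd(\tau)=\delta^2$, and neither implication can be reversed. Our main result (Theorem~\ref{thm:main}) is that, for every $\cP$,
\[
\fd(\tau)=\delta^2\quad\Longrightarrow\quad M_0'\cap M_k^\omega=P_k\ \text{ for all }k,
\]
and that the $M_k$ are then full II$_1$ factors with standard invariant $\cP$. The bound is optimal: every $\cP$ has traces of dimension arbitrarily close to $\delta^2$ for which $M_0$ is not a factor. We also prove the corresponding theorem for the calculus on single strings (Theorem~\ref{thm:single}), which answers a question from \cite[\S3.3]{cds}.

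Once factoriality is known, much less is needed for indecomposability. If $M_0$ and $M_1$ are II$_1$ factors and $\fd(\tau)>1$, then both are full and prime, and neither has property (T) (Theorem~\ref{thm:one}). The constant $1$ cannot be lowered.

To our knowledge this is new even for ordinary tuples $X_1,\dots,X_n$, $n\ge2$. Dabrowski \cite{dab} proved that $\Phi^*<\infty$ excludes property $\Gamma$ and that $\chi^*>-\infty$ gives factoriality; for an operator-valued computation of centers see \cite{lee}. He also raised the question of deriving from $\chi^*>-\infty$ the conclusions which Voiculescu \cite{voi3} and Ge \cite{ge} had drawn from microstates. Corollary~\ref{cor:scalar} does so for property $\Gamma$ and primeness. We do not obtain absence of Cartan subalgebras. The microstates theorems \cite{voi3,ge,js} do not imply ours, since the microstates quantities are the smaller ones \cite{bcg}, and the two entropies can differ \cite{oai}. The methods of \cite{pet,di,kw} start from a closable derivation, which our hypotheses do not supply.

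We work instead with the algebras generated by semicircular perturbations $X+\sqrt t\,S$. The main new fact is that, for all but countably many $t$, the orthogonal complement of $W^*(X+\sqrt t\,S)$ in $L^2(W^*(X,S))$ is a coarse bimodule. Its proof separates signal from noise by the type of bimodule they generate. This idea was used over abelian subalgebras by Major and Shlyakhtenko \cite{ms}, following \cite{voi3}, and there is a related regularity result at almost every time in \cite{dab2}. We then prove a commutator identity modelled on the one in \cite{dab}. The limit of conditional expectations that appears in it is in the spirit of \cite{cs}.

The paper is organized as follows. Section~\ref{sec:graded} describes the graded algebras and their perturbations. Section~\ref{sec:dim} introduces the dimension and proves the statement on coarse bimodules. The commutator identity and its applications occupy \S\ref{sec:analysis}. Examples showing sharpness are given in \S\ref{sec:examples}, and \S\ref{sec:single} treats single strings.

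\section{Graded algebras and their semicircular perturbations}\label{sec:graded}

\subsection{Background}
Throughout, $\cP$ is a (spherical) subfactor planar algebra with $\delta>1$, and $\omega$ is a free ultrafilter on $\mathbb N$. A \emph{cable} is a pair of adjacent strings.

Let $\cG$ be the direct sum, over $k,l,n\ge0$, of the spaces of boxes with $k$ strings on the left, $l$ strings on the right and $n$ cables on top, the upper left corner being unshaded. We call $n$ the degree. Boxes are multiplied by placing them side by side, with product zero if the side strings do not match. The adjoint is reflection. If $1_k$ denotes $k$ horizontal strings, then $Gr_k=1_k\cG1_k$. The degree zero part $\cB$ satisfies $1_k\cB1_k=P_k$ and contains the Jones projections $\je_i$.

Adding a string at the bottom defines a $*$-homomorphism $\iota:\cG\to\cG$, which gives the inclusions $Gr_k\subset Gr_{k+1}$. Besides $\cup\in Gr_0$ we use the self-adjoint element $X\in Gr_1$, consisting of one cable whose two strings run to the left and to the right.

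As in \cite{cds}, a $\cP$-trace $\tau$ is given by rotation invariant elements $T_n\in P_n$ with $T_0=1$. Capping the cables by $T_n$ defines $\cE:\cG\to\cB$. Closing the side strings as well gives a trace $\Tr$, which equals $\delta^k\tau_k$ on $Gr_k$. \emph{We always assume that $\tau$ is positive and bounded}: each $\tau_k$ is a state, and $Gr_k$ acts boundedly on its GNS space.

In $\cB$, the projection $1_k$ is equivalent to a subprojection of $1_{k+2}$. So the GNS construction for $(\cG,\Tr)$ gives a semifinite von Neumann algebra $\cM$ with $1_k\cM1_k=M_k=W^*(Gr_k,\tau_k)$. We use the same letter for an element of $\cG$ and its image in $\cM$, and put $\ip ab=\Tr(b^*a)$.

The closure $B$ of $\cB$ is a direct sum of type I factors. Choose a minimal projection $p_v\in\cB$ in each of them. In the degree one part of each $p_v\cG p_w$ choose a basis $(x_g)$ which is orthogonal for the inner product of $\cP$, with squared norms $\Tr(p_v)\Tr(p_w)$. We regard $g$ as an edge from $g_-=v$ to $g_+=w$, and arrange that $x_g^*=x_{\bar g}$ for an involution $g\mapsto\bar g$. The algebra $\cG$ is generated by $\cB$ and the $x_g$; compare \cite{gjs2}.

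\subsection{Semicircular perturbations}\label{sec:noise}
Define $\tilde\cG$ like $\cG$, except that each cable is now either plain or marked. Let $s_g$ and $S$ be the marked copies of $x_g$ and $X$. To extend $\cE$, sum over the non-crossing pairings of the marked cables, join paired cables, and cap the plain cables in each resulting region by the appropriate $T_n$.

This rule is the moment formula for a $B$-valued semicircular family $(s_g)$ which is free from $\cM$ with amalgamation over $B$ \cite{shl}. Thus $\tilde\cG$ generates a semifinite algebra $\tilde\cM\supset\cM$, with trace-preserving expectation $E:\tilde\cM\to\cM$, and $\cF=L^2(\tilde\cM)$ is a Fock space:
\begin{equation}\label{eq:fock}
\cF=L^2(\cM)\oplus\cF^+,\qquad \cF^+=\bigoplus_g L^2(\cM)p_{g_-}\otimes p_{g_+}\cF .
\end{equation}
Let $\ell_g\eta=p_{g_-}\otimes p_{g_+}\eta$, placed in the summand $g$. Then
\begin{equation}\label{eq:ell}
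s_g=\ell_g+\ell_{\bar g}^*,\qquad \ell_g^*\,a\,\ell_h=\delta_{g=h}\Tr(p_{g_-}a)\,p_{g_+}\quad(a\in\cM).
\end{equation}
We write $\rho(b)$ for right multiplication by $b$. The operators $\ell_g$ commute with $\rho(\cM)$.

The boxes with exactly one marked cable span a dense subspace of
\[
\cK=\bigoplus_g L^2(\cM)p_{g_-}\otimes p_{g_+}L^2(\cM)\subset\cF^+ .
\]
The formula $(a\otimes b^{op})\gamma=a\gamma b$ makes $\cK$ a normal $\cM\bar\otimes\cM^{op}$-module. It is generated as a bimodule by the vectors $\iota^m(S)$, $m\geq0$.

For $t>0$ write $\eps=\sqrt t$. Replacing each cable by the plain cable plus $\eps$ times the marked one defines a $*$-homomorphism $\cG\ni y\mapsto y_t\in\tilde\cG$. In operator norm,
\[
y_t=y+\eps\,dy+O(\eps^2),
\]
where $dy\in\cK$ is the sum of all ways of marking one cable of $y$. Let $\cM_t$ be the von Neumann algebra generated by the $y_t$, let $E_t$ be the trace-preserving expectation onto it, and let $e_t$ be the projection of $\cF$ onto $L^2(\cM_t)$.

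On $\cF$, the map $\iota$ is $\delta^{1/2}$ times an isometry, and its adjoint closes the bottom string. Both maps preserve $L^2(\cM_t)$ and $\cK$. Hence $\iota$ commutes with $e_t$ and with the projection $P_\cK$ onto $\cK$.

\begin{lemma}\label{lem:wick}
For $y\in\cG$ and $t>0$ there is $f\in\cG$, with $f-y$ of lower degree than $y$, such that $E(y_t)=f$ and $P_\cK y_t=\eps\,df$. If $y\in 1_k\cG1_l$, then so is $f$.
\end{lemma}

\begin{proof}
Expand a monomial $y_t$ by \eqref{eq:ell}. In $E(y_t)$ all marked cables are paired. Each outermost arc, together with everything under it, becomes an element of $\cB$, and the other cables survive. This defines $f$. In $P_\cK y_t$ exactly one marked cable is unpaired, and it lies under no arc. So these terms arise by marking one surviving cable in a term of $f$.
\end{proof}

\subsection{The symmetric enveloping algebra}\label{sec:sym}
Recall from \cite{cds} the tracial $*$-algebra $Gr_1\boxtimes Gr_1^{op}$. It is spanned by boxes with two strings on each side and with cables on top and at the bottom, and we give it the trace $\Tr^\boxtimes=\delta^2\,\tau_1\boxtimes\tau_1^{op}$.

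For such a box $Q$, define $Q\#S\in1_1\cK1_1$ as follows. Bend the two right strings to the top and mark them, bend the bottom cables to the top after them, and bend the lower left string to the right side. Then $1\#S=S$. Moreover $(\partial y)\#S=dy$ for $y\in Gr_1$, where $\partial$ is the difference quotient of \cite{cds}.

\begin{lemma}\label{lem:sym}
The algebra $Gr_1\boxtimes Gr_1^{op}$ generates a finite von Neumann algebra $\cS\supset M_1\bar\otimes M_1^{op}$, and $Q\mapsto Q\#S$ identifies $L^2(\cS)$ with $1_1\cK1_1$. Left multiplication by a box has the form $\gamma\mapsto a\,\iota^m(\gamma)\,b$ with $a,b\in\cG$.
\end{lemma}

\begin{proof}
Pairing the two marked cables gives $\ip{Q\#S}{Q'\#S}=\Tr^\boxtimes(Q'^*Q)$, and the range of $Q\mapsto Q\#S$ is dense. Let $Q$ have $n$ bottom cables. In $(QQ')\#S$, the following $m=2n+2$ strings of $Q$ pass underneath $Q'\#S$: the lower right string, the bottom strings and the lower left string. So we may take for $a$ the box $Q$ with these strings bent to the right, and for $b$ the Temperley--Lieb diagram which leads them to their destinations. In particular, left multiplications are bounded.
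\end{proof}

\section{Free entropy dimension and planar algebras}\label{sec:dim}

\subsection{The dimension of a trace}
We have $\|S\|_2^2=\delta^2$. As in the scalar case \cite{voi5}, $t^{-1/2}E_t(S)$ is, up to a constant factor, the conjugate variable of the trace $y\mapsto\Tr(y_t)$. The following is therefore the planar form of the dimension $\delta^\star$ of \cite{cs}.

\begin{definition}
Put $\Phi(t)=t^{-1}\|E_t(S)\|_2^2$ and
\[
\fd(\tau)=\delta^2-\liminf_{t\to0}\,t\,\Phi(t)=\limsup_{t\to0}\|S-E_t(S)\|_2^2 .
\]
We say that $\tau$ has \emph{finite free entropy} if $\int_0^1\Phi(t)\,dt<\infty$.
\end{definition}

\begin{proposition}\label{prop:fisher}
If $\tau$ has finite free Fisher information in the sense of \cite{cds}, then it has finite free entropy. If $\tau$ has finite free entropy, then $\fd(\tau)=\delta^2$.
\end{proposition}

\begin{proof}
Finite Fisher information means that $|\ip{df}{S}|=|\Tr^\boxtimes(\partial f)|\le C\|f\|_2$ for $f\in Gr_1$. For $y\in Gr_1$, Lemma~\ref{lem:wick} then gives
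\[
|\ip{y_t}{S}|=\eps|\ip{df}{S}|\le C\eps\|E(y_t)\|_2\le C\eps\|y_t\|_2 ,
\]
so $\Phi(t)\le C^2$. The second statement holds because $1/t$ is not integrable at $0$.
\end{proof}

\subsection{A coarse bimodule}
A bimodule over a von Neumann algebra $N$ is \emph{coarse} if the two actions extend to a normal representation of $N\bar\otimes N^{op}$. Equivalently, it embeds in a multiple of $L^2(N)\otimes L^2(N)$. Every bimodule has a largest coarse sub-bimodule, and we call its orthogonal complement the \emph{singular part}. The projection onto the singular part commutes with all bimodule maps, and so it preserves every closed sub-bimodule.

\begin{theorem}\label{thm:coarse}
The function $\Phi$ is non-increasing. For all but countably many $t>0$, the $\cM_t$-bimodule $\cF\ominus L^2(\cM_t)$ is coarse.
\end{theorem}

\begin{proof}
Let $(s_g(t))_{t\ge0}$ be a free Brownian motion, obtained by using creation operators indexed by $g\otimes1_{[0,t]}$. Orthogonal real functions in $L^2(\mathbb R_+)$ give families that are free from each other and from $\cM$ over $B$. We may realize $\cM_t$ as the algebra generated by $B$ and the $x_g+s_g(t)$, and $\cF$ as $\cF_t=L^2(W^*(\cM,s_g(t):g))$.

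Let $\cN_t$ be generated by all $\cM_{t'}$ with $t'\ge t$. It is generated by $\cM_t$ and the increments after time $t$, so by freeness
\begin{equation}\label{eq:markov}
E_{\cN_t}\zeta=E_{\cM_t}\zeta\qquad(\zeta\in\cF_t).
\end{equation}
Fix $r<t$. The family $s_g'=(t\,s_g(r)-r\,s_g(t))/(t-r)$ is uncorrelated with $s_g(t')$ for all $t'\ge t$. It is therefore centered and free over $B$ from $W^*(\cM,\cN_t)$. Writing $S(t)$ for the process corresponding to $S$, we get $E_{\cN_t}(S(t)/t)=E_{\cN_t}E_{\cN_r}(S(r)/r)$. With \eqref{eq:markov} this gives $\Phi(t)\le\Phi(r)$.

Let $\cF'$ be the $L^2$-space of the algebra generated by $\cM$, the $s_g(t)$ and the $s'_g$. Let $\Pi$ be the projection onto its singular part over $\cM_t$. As in \eqref{eq:fock},
\[
\cF'\ominus\cF_t=\bigoplus_g\cF_tp_{g_-}\otimes p_{g_+}\cF',
\]
which is coarse. Hence $\Pi=\Pi P_{\cF_t}$, and the range of $\Pi$ is the singular part $\mathcal H_t$ of $\cF_t$. Now observe that
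\[
x_g+s_g'=\frac{t\,(x_g+s_g(r))-r\,(x_g+s_g(t))}{t-r}\in\cN_r .
\]
Let $\mathcal L\subset L^2(\cN_r)$ be the closed span of the words in $\cB$, the $x_g+s_g(t)$ and the $x_g+s_g'$. It is an $\cM_t$-sub-bimodule of $\cF'$, so $\Pi\mathcal L\subset\mathcal L$.

The projection of such a word onto $\cF_t$ is the same word with $x_g$ in place of $x_g+s'_g$, plus a combination of shorter words in $\cB$, the $x_g+s_g(t)$ and the $x_g$. By induction on the length, $P_{\cF_t}\mathcal L$ is dense in $\cF_t$. Thus $\Pi\mathcal L=\Pi P_{\cF_t}\mathcal L$ is dense in $\mathcal H_t$, and we conclude that
\[
\mathcal H_t\subset L^2(\cN_r)\qquad\text{for every }r<t .
\]
The projections onto the spaces $L^2(\cN_t)$ form a monotone family on a separable Hilbert space. So they are strongly continuous outside a countable set of times. At a point of continuity, $\mathcal H_t\subset L^2(\cN_t)\cap\cF_t$, and this intersection is $L^2(\cM_t)$ by \eqref{eq:markov}.
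\end{proof}

\subsection{Passing to the limit}
Since $\Phi$ is non-increasing, $t'\Phi(t')\le(t'/t)\,t\Phi(t)$ for $t'>t$. We can therefore find a sequence of times tending to $0$, avoiding the exceptional set of Theorem~\ref{thm:coarse}, along which $t\Phi(t)$ tends to its lower limit. Passing to a subsequence, we may assume that $e_t$ converges weakly. \emph{From now on $t$ runs through this sequence.} Define an operator on $\cK$ by
\[
\Sigma=\lim_{t\to0}P_\cK(1-e_t)P_\cK\qquad\text{(weak limit)}.
\]

The projection $e_t$ commutes with left and right multiplication by $y_t$, and $y_t\to y$ in norm. So $\Sigma$ is an $\cM$-bimodule map, and $e_t\to1$ strongly on $L^2(\cM)$. Also $0\le\Sigma\le1$, $\Sigma$ commutes with $\iota$, and $\ip{\Sigma S}{S}=\fd(\tau)$. Since the $\iota^m(S)$ generate $\cK$,
\begin{equation}\label{eq:max}
\fd(\tau)=\delta^2\iff\Sigma=1\iff\|e_t\gamma\|_2\to0\ \text{ for all }\gamma\in\cK .
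\end{equation}

\begin{lemma}\label{lem:psi}
There are unital completely positive maps $\Psi_t:B(\cF)\to B(\cF)$ such that
\begin{enumerate}
\item[(a)] $\Psi_t(aTb)=a\Psi_t(T)b$ for $a,b\in\cM_t$, and $\Psi_t(a)=E_t(a)$ for $a\in\tilde\cM$;
\item[(b)] $[\Psi_t(T),\rho(b)]=e_t[T,\rho(b)]e_t$ for $b\in\cM_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:coarse} there is a bimodular partial isometry $U:\cF\to L^2(\cM_t)\otimes(L^2(\cM_t)\otimes\ell^2)$ with $U^*U=1-e_t$. Put $\Psi_t(T)=e_tTe_t+U^*(e_tTe_t\otimes1)U$. The second summand commutes with $\rho(\cM_t)$, and $e_tae_t=E_t(a)e_t$.
\end{proof}

The next lemma is a variant of the absence of atoms under maximal dimension, for which see \cite{msw}.

\begin{lemma}\label{lem:atoms}
Assume that $\Sigma=1$. Let $p\in\cB$ be a projection, let $y=y^*\in p\cG p$, and let $a\in p\cM p$ be the kernel projection of $y$. Then $a\,dy\,a=0$.
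\end{lemma}

\begin{proof}
Put $z_t=y_t/\eps$. Then $z_ta=dy\,a+O(\eps)$, so $\|z_ta\|\le C$. Fix $K>0$ and let $h_t=z_t1_{[-K,K]}(z_t)\in\cM_t$. By \eqref{eq:max},
\[
\|h_ta\|_2^2=\Tr(h_tz_ta)=\ip{e_t(dy\,a)}{h_t}+O(\eps)\to0 .
\]
Since $|z_t-h_t|\le z_t^2/K$, we have $\|a(z_t-h_t)a\|\le C^2/K$. Hence $\|a\,dy\,a\|_2\le C^2\Tr(p)^{1/2}/K$ for every $K$.
\end{proof}

\section{Free analysis without conjugate variables}\label{sec:analysis}

\subsection{A commutator identity}\label{sec:identity}
Fix a projection $p\in\cB$ and a unital $*$-subalgebra $\cY\subset p\cG p$ which generates a \emph{diffuse} von Neumann algebra $N\subset p\cM p$. Let $u=(u_m)$ be a sequence of unitaries of $p\cM p$ representing an element of $N'\cap(p\cM p)^\omega$.

We usually omit the index $m$. For scalars or vectors depending on $t$ and $m$, we write $A\approx A'$ if $\lim_{t\to0}\lim_{m\to\omega}\|A-A'\|=0$. We say that $u$ \emph{commutes} with a vector $\gamma$ if $\lim_\omega\|u_m\gamma-\gamma u_m\|_2=0$.

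\begin{lemma}\label{lem:small}
Let $T=a\ell_g$ with $a\in p\cM p_{g_-}$. Then $\Psi_t(RT^*)u\approx0$ for every $R\in B(\cF)$.
\end{lemma}

\begin{proof}
By the Schwarz inequality it suffices to show that $\ip{\Psi_t(TT^*)u}{u}\approx0$. Let $v\in C^*(\cY)$ be unitary. Its norm distance to $\cM_t$ tends to $0$, and $\rho(v)$ commutes with $TT^*$. By Lemma~\ref{lem:psi}(a), then $[u,v]\approx0$, and then Lemma~\ref{lem:psi}(b),
\[
\ip{\Psi_t(vTT^*v^*)u}{u}\approx\ip{\Psi_t(TT^*)v^*u}{v^*u}\approx\ip{\Psi_t(TT^*)(uv^*)}{uv^*}\approx\ip{\Psi_t(TT^*)u}{u}.
\]
The operator $vTT^*v^*$ equals $\ip{\cdot}{va}va\otimes1$ on the summand $g$ of \eqref{eq:fock}, and vanishes on the other summands. As $N$ is diffuse, Kaplansky's theorem provides a weakly null sequence of unitaries in $C^*(\cY)$. So for any $n$ we can choose unitaries $v_1,\dots,v_n$ with the vectors $v_ia$ so nearly orthogonal that $\|\sum_iv_iTT^*v_i^*\|\le2\|a\|_2^2$. Summing over $i$ gives
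\[
\limsup_{t\to0}\lim_{m\to\omega}\ip{\Psi_t(TT^*)u}{u}\le 2\|a\|_2^2\Tr(p)/n .\qedhere
\]
\end{proof}

Define a contraction $\alpha$ of $p\cK p$ by $\alpha(\gamma)=\lim_\omega u_m\gamma u_m^*$, the limit being weak. It commutes with $N\bar\otimes N^{op}$ and with every bounded $p\cM p$-bimodule map, in particular with $\Sigma$. Moreover, $\alpha(\gamma)=\gamma$ if and only if $u$ commutes with $\gamma$.

\begin{proposition}\label{prop:key}
There are vectors $W_t\in p\cK p$ such that, for every $y\in\cY$,
\[
[y,W_t]\longrightarrow(\alpha-1)\Sigma\,dy\qquad\text{weakly as }t\to0 .
\]
\end{proposition}

\begin{proof}
Consider a finite sum $\beta=\sum_iT_i\eta_i\in\cF^+$, where $T_i=a_i\ell_{g_i}$, $a_i\in\cM p_{(g_i)_-}$ and $\eta_i\in p_{(g_i)_+}\cF$. By \eqref{eq:ell}, $T_j^*T_i\in\cB$, so it is fixed by $\Psi_t$. The Schwarz inequality gives
\begin{equation}\label{eq:ks}
\Big\|\sum_i\Psi_t(RT_i)\eta_i\Big\|^2\le\|R\|^2\sum_{i,j}\ip{\Psi_t(T_j^*T_i)\eta_i}{\eta_j}=\|R\|^2\|\beta\|^2\qquad(R\in B(\cF)).
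\end{equation}
In particular $C_t\beta=\sum_i\Psi_t(T_i)\eta_i$ defines a contraction $C_t:\cF^+\to\cF$. We define $W_t$ by
\[
\ip{\gamma}{W_t}=\eps^{-1}\lim_{m\to\omega}\ip{C_t(\gamma u_m)}{u_m}\qquad(\gamma\in p\cK p).
\]
Fix $y\in\cY$ and put $z=(y_t-y)/\eps=dy+O(\eps)$. Since $u$ commutes with $y$,
\begin{equation}\label{eq:W}
\ip{\gamma}{[y^*,W_t]}=\eps^{-1}\lim_{m\to\omega}\ip{C_t[y,\gamma u]}{u}.
\end{equation}
By Lemma~\ref{lem:psi} and the relation $[\rho(y),T_i]=0$,
\begin{equation}\label{eq:four}
\eps^{-1}C_t[y,\beta]=\eps^{-1}[y_t,C_t\beta]-\sum_i\Psi_t(zT_i)\eta_i+\sum_i\Psi_t(T_i)(\eta_iz)+\sum_ie_t[\rho(z),T_i]e_t\eta_i .
\end{equation}
The three sums have norms at most $\|z\|\|\beta\|$, $\|z\|\|\beta\|$ and $2\|z\|\|\beta\|$. Here we used \eqref{eq:ks}, and the fact that $\rho(z)$ and $e_t$ act boundedly on the second leg of $\cF^+$. For the first term of \eqref{eq:four} we have
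\[
\eps^{-1}\ip{[y_t,C_t\beta]}{u}=\ip{C_t\beta}{[z^*,u]}+\eps^{-1}\ip{C_t\beta}{[y^*,u]},
\]
and the last summand disappears as $m\to\omega$. It follows that $\|[y^*,W_t]\|_2$ is bounded independently of $t$.

It therefore suffices to compute the limit of \eqref{eq:W} for $\gamma=as_gb$, with $a\in p\cG p_{g_-}$ and $b\in p_{g_+}\cG p$. Then $\beta=\gamma u=T\eta$, where $T=a\ell_g$ and $\eta=bu$. Write $dy=\sum y's_hy''$, a finite sum with $y',y''\in\cG$. We pair the four terms of \eqref{eq:four} with $u$, replacing $z$ by $dy$.

\emph{First term.} Since $\|b-b_t\|\to0$, Lemmas~\ref{lem:psi}(a) and~\ref{lem:small} give
\[
C_t\beta\approx\Psi_t(a\ell_gb)u=E_t(\gamma)u-\Psi_t(a\ell_{\bar g}^*b)u\approx E_t(\gamma)u .
\]
So this term contributes $\ip{E_t(\gamma)u}{[dy^*,u]}=\ip{e_t\gamma}{dy^*-u\,dy^*u^*}$.

\emph{Second term.} By \eqref{eq:ell}, $dy\,T=\sum y'\ell_hy''T+w$, where $w=E(dy\,as_g)\in\cG$. The terms beginning with $y'\ell_h$ are negligible by Lemma~\ref{lem:small}, and $\Psi_t(w)=E_t(w)\to w$ in norm. The contribution is $-\ip{wbu}{u}=-\Tr(dy\,\gamma)=-\ip{\gamma}{dy^*}$.

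\emph{Third term.} This is $\ip{\eta\,dy}{\Psi_t(T^*)u}\approx0$, again by Lemma~\ref{lem:small}.

\emph{Fourth term.} On the Fock space, left creation commutes with right creation, and it commutes with right annihilation except on $L^2(\cM)$. Thus $F=[\rho(dy),T]$ vanishes on $\cF^+$, and $F\zeta=E(as_g\zeta\,dy)$ for $\zeta\in L^2(\cM)$. By \eqref{eq:ell}, $F$ is a finite rank operator on $L^2(\cM)$. Hence $e_tFe_t\to F$ in norm, and the contribution is $\ip{F\eta}{u}=\Tr(u^*\gamma u\,dy)=\ip{\gamma}{u\,dy^*u^*}$.

The sum of the four contributions is $\ip{(1-e_t)\gamma}{u\,dy^*u^*-dy^*}$. Letting $m\to\omega$ and then $t\to0$, we obtain $\ip{\gamma}{(\alpha-1)\Sigma\,dy^*}$. It remains to replace $y$ by $y^*$.
\end{proof}

Write $\Delta_y=y\otimes1-1\otimes y^{op}$, so that $[y,W]=\Delta_yW$. A \emph{cycle} for $\cY$ is a finite family of pairs $(c_j,y_j)$ with $c_j\in N\bar\otimes N^{op}$, $y_j\in\cY$ and $\sum_jc_j\Delta_{y_j}=0$. For a cycle we have $\sum_jc_j[y_j,W_t]=0$, and Proposition~\ref{prop:key} gives:

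\begin{corollary}\label{cor:cycle}
For every cycle, $u$ commutes with $\Sigma\sum_jc_j\,dy_j$.
\end{corollary}

\begin{corollary}\label{cor:kill}
Assume that $\Sigma=1$. Let $y_1,y_2\in p\cG p$, where $y_1$ is self-adjoint and has no eigenvalues in $p\cM p$. Let $\Pi$ be a bounded $p\cM p$-bimodule map on $p\cK p$ with $\Pi\,dy_1=0$. Then every unitary in $\{y_1,y_2,y_2^*\}'\cap(p\cM p)^\omega$ commutes with $\Pi\,dy_2$.
\end{corollary}

\begin{proof}
Let $\cY$ be the unital $*$-algebra generated by $y_1$ and $y_2$. The operator $\Delta_{y_1}$ is injective, so $w=\Delta_{y_2}\Delta_{y_1}^{-1}$ is affiliated with the finite algebra $N\bar\otimes N^{op}$. The bounded operators $c_2=(1+ww^*)^{-1}$ and $c_1=-c_2w$ form a cycle. Applying $\Pi$ to the equation $(1-\alpha)(c_1dy_1+c_2dy_2)=0$ gives $c_2(1-\alpha)\Pi\,dy_2=0$. Finally, $c_2$ is injective in every normal representation.
\end{proof}

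\subsection{Application: Factoriality and higher relative commutants}
For $0\le j\le k$, let $A_{j,k}\subset P_k$ be the algebra of elements whose top $j$ strings are straight. It commutes with $M_j$. Splitting the cable by means of the Jones--Wenzl idempotent, as we do next, is an idea from \cite{cds}.

\begin{lemma}\label{lem:comm}
Assume that $\fd(\tau)=\delta^2$. Then $\cup$ has no eigenvalues, and $\{\cup,X\}'\cap M_k^\omega=A_{1,k}$ for $k\ge1$.
\end{lemma}

\begin{proof}
We have $\Sigma=1$ by \eqref{eq:max}. Let $a\in M_0$ be an eigenprojection of $\cup$. Then $\|a\,(d\cup)\,a\|_2^2=\delta\,\tau_0(a)^2$, so $a=0$ by Lemma~\ref{lem:atoms}. The inclusions $M_0\subset M_k$ preserve the law of $\cup$.

Now work in $M_k$, and put $S_1=d\cup$ and $S_2=S-\delta^{-1}S_1$. Let $E_A$ be the trace-preserving expectation of $M_k$ onto $A_{1,k}$. Joining the two marked cables gives, for $b\in M_k$,
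\[
E(S_1bS_1)=\delta\,\cE(b),\qquad E(SbS_1)=E(S_1bS)=\cE(b),\qquad E(SbS)=\delta\,E_A(b).
\]
Therefore
\begin{equation}\label{eq:cov}
E(S_2bS_1)=0,\qquad E(S_2bS_2)=\delta E_A(b)-\delta^{-1}\cE(b).
\end{equation}
Let $\Pi$ be the projection of $1_k\cK1_k$ onto the orthogonal complement of $M_kS_1M_k$. Then $\Pi(d\cup)=0$ and $\Pi\,dX=S_2$. By Corollary~\ref{cor:kill}, any unitary $u\in\{\cup,X\}'\cap M_k^\omega$ commutes with $S_2$. So \eqref{eq:cov} gives the following equality in $M_k^\omega$:
\[
(\delta-\delta^{-1})u=\delta E_A(u)-\delta^{-1}\cE(u).
\]
The right side lies in the finite-dimensional algebra $P_k$, and $\delta>1$. Hence $u=\cE(u)$, and then $u=E_A(u)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $\cP$ be a subfactor planar algebra with $\delta>1$, and let $\tau$ be a positive bounded $\cP$-trace with $\fd(\tau)=\delta^2$. Then
\[
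M_j'\cap M_k^\omega=A_{j,k}\qquad(0\le j\le k).
\]
In particular, the $M_k$ are full II$_1$ factors. They form the Jones tower of $M_0\subset M_1$, and the standard invariant of this inclusion is $\cP$.
\end{theorem}

\begin{proof}
The case $j=1$ follows from Lemma~\ref{lem:comm}. Suppose that $z\in A_{i,k}$ commutes with $\je_i$, where $1\le i<k$. Then $z\je_i=\je_iz\je_i=z'\je_i$ for some $z'\in A_{i+1,k}$. Multiplication by $\je_i$ is injective on $A_{i,k}$, so $z=z'$. Since $\je_1,\dots,\je_{j-1}\in M_j$, the formula follows for all $j\ge1$. Taking $j=k$ shows that $M_k$ is a factor for $k\ge1$. It is of type II$_1$ because $\cup$ has no eigenvalues.

Capping off the top two side strings identifies $M_0\subset M_k$ with $\je_1M_2\je_1\subset\je_1M_{k+2}\je_1$. As $M_2$ is a factor,
\[
(\je_1M_2\je_1)'\cap\je_1M_{k+2}^\omega\je_1=(M_2'\cap M_{k+2}^\omega)\je_1=A_{2,k+2}\,\je_1 .
\]
The right side corresponds to $P_k$, which proves the case $j=0$.

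The rest is as in \cite{gjs1}. The diagrams give $\je_kx\je_k=E_{M_{k-1}}(x)\je_k$ for $x\in M_k$, as well as $E_{M_k}(\je_k)=\delta^{-2}$ and $M_{k+1}\je_k=M_k\je_k$. Thus $M_k\je_kM_k$ spans an ideal of the factor $M_{k+1}$, and $M_{k+1}$ is the basic construction for $M_{k-1}\subset M_k$. On the relative commutants, the products, inclusions, Jones projections and the expectations onto $M_0'\cap M_{k-1}$ and $M_1'\cap M_k$ are given by the usual tangles of $\cP$. These determine the standard invariant.
\end{proof}

\subsection{Further applications: Property $\Gamma$, primeness and property (T)}
We now drop the assumption that the dimension is maximal. The expectation $E_{M_0}:M_1\to M_0$ is a normalized partial trace, so it satisfies the Pimsner--Popa inequality $E_{M_0}(x)\ge\delta^{-2}x$ for $x\ge0$.

\begin{lemma}\label{lem:rank}
Assume that $M_1$ is diffuse and that $\Sigma\sum_jc_j\,dy_j=0$ for every cycle for $Gr_1$. Then $\fd(\tau)\le1$.
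\end{lemma}

\begin{proof}
The algebra $M_0$ is diffuse. Indeed, if $a\in M_0$ were a minimal projection, the Pimsner--Popa inequality would give $\tau_1(b)\ge\delta^{-2}\tau_1(a)$ for every nonzero projection $b\le a$ in $M_1$.

By Lemma~\ref{lem:sym}, $\Sigma$ commutes with the left action of $\cS$ on $L^2(\cS)$. It is thus right multiplication by some $\sigma\in\cS$ with $0\le\sigma\le1$ and $\Tr^\boxtimes(\sigma)=\fd(\tau)$. Let $\mathbf f=\delta^{-1}{\supset\subset}\in\cS$. This projection has $\Tr^\boxtimes(\mathbf f)=1$ and commutes with $M_0\bar\otimes M_0^{op}$. Moreover $\partial y=\mathbf f\,\partial y$ for $y\in Gr_0$.

Let $\theta>0$. The coarse bimodule of $M_0$ has no nonzero central vectors. So there are self-adjoint $y_1,\dots,y_n\in Gr_0$ and $\lambda>0$ such that, with $D=\sum_j\Delta_{y_j}^2$, the projection $\kappa=1_{[0,\lambda]}(D)$ satisfies $\Tr^\boxtimes(\kappa)<\theta$. Let $1-c$ be the left support of $\Delta_X\kappa$. Then $\Tr^\boxtimes(1-c)<\theta$, and
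\[
(c,X),\qquad \big(-c\,\Delta_X(1-\kappa)D^{-1}\Delta_{y_j},\ y_j\big)\quad(1\le j\le n)
\]
is a cycle. As $\partial X=1$, the hypothesis gives
\[
c\,\sigma=c\,\Delta_X\,\mathbf f\,(1-\kappa)D^{-1}\sum_j\Delta_{y_j}(\partial y_j)\,\sigma .
\]
Hence the support of $c\sigma$ has trace at most $1$, and that of $\sigma$ has trace at most $1+\theta$. So $\Tr^\boxtimes(\sigma)\le1+\theta$.
\end{proof}

The next two lemmas follow the deformation/rigidity pattern of \cite{pet,popa}, with $E_t$ in the role of the deformation.

\begin{lemma}\label{lem:uniform}
Assume that $M_0$ and $M_1$ are II$_1$ factors, and let $N$ be one of them. Suppose that $\sup_{u\in\mathcal U}\|u-E_t(u)\|_2\to0$ for some group of unitaries $\mathcal U$ generating $N$. Then $\fd(\tau)\le1$.
\end{lemma}

\begin{proof}
Put $L=1_1\tilde\cM1_1$ and $L_t=1_1\cM_t1_1$, and let $\xi=1\otimes1\in L^2(L)\otimes_{L_t}L^2(L)$. For $x\in L$ we have $\|x\xi-\xi x\|=\sqrt2\,\|x-E_t(x)\|_2$. The vector $v_t$ of least norm in the closed convex hull of $\{u\xi u^*:u\in\mathcal U\}$ is $N$-central, and $\|v_t-\xi\|\to0$. Consequently $E_t\to\mathrm{id}$ uniformly in $\|\cdot\|_2$ on the unit ball of $N$. Expanding in a finite Pimsner--Popa basis \cite{pp}, we get the same on the unit ball of $M_1$. So we may assume that $N=M_1$.

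The contraction $\Theta(a\otimes b)=aE_t(b)$ into $L^2(L)$ is left $L$-linear and right $L_t$-linear. Put $w_t=\Theta(v_t)$, so that $\|w_t-1\|_2\to0$. For $y\in Gr_1$ and $z=(y_t-y)/\eps$,
\[
yw_t=\Theta(v_ty)=w_ty_t-\eps\,\Theta(v_tz).
\]
Hence $\eps^{-1}[y,w_t]=w_tz-\Theta(v_tz)=(1-e_t)dy+o(1)$ in $\|\cdot\|_2$. Projecting onto $\cK$, we find that $[y,\eps^{-1}P_\cK w_t]\to\Sigma\,dy$ weakly. Thus the hypothesis of Lemma~\ref{lem:rank} holds.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $N_1\subset M_1$ be a non-amenable subfactor. Then $\|u-E_t(u)\|_2\to0$ uniformly over the unitaries $u\in N_1'\cap M_1$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence there are such unitaries $u_t$ for which $\zeta_t=u_t-E_t(u_t)$ has $2$-norm bounded below. Taking a limit along an ultrafilter, define a positive functional on $B(\cF)$ by $\psi(T)=\lim\ip{\Psi_t(T)\zeta_t}{\zeta_t}$. Then $\psi(1_1)>0$.

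Let $a\in N_1$ and $\hat a=E_t(a)$. Since $\|\zeta_t\|\le2$ and $\|a-\hat a\|_2\to0$, the Schwarz inequality and Lemma~\ref{lem:psi}(a) give
\[
\psi(aT)=\lim\ip{\Psi_t(T)\zeta_t}{\hat a^*\zeta_t},\qquad\psi(Ta)=\lim\ip{\Psi_t(T)\hat a\zeta_t}{\zeta_t}.
\]
We have $\|[\hat a,\zeta_t]\|_2\le\|[\hat a,u_t]\|_2\le2\|a-\hat a\|_2$, and likewise for $\hat a^*$. Since $e_t\zeta_t=0$, Lemma~\ref{lem:psi}(b) gives $\Psi_t(T)(\zeta_t\hat a)=(\Psi_t(T)\zeta_t)\hat a$. So the two limits agree. Thus a multiple of $\psi$ is a hypertrace for $N_1$ on $B(1_1\cF)$, and $N_1$ is amenable \cite{connes}. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:one}
Assume that $\fd(\tau)>1$. Then $M_1'\cap M_1^\omega$ is not diffuse. If $M_0$ and $M_1$ are II$_1$ factors, then both are full and prime, and neither has property (T).
\end{theorem}

\begin{proof}
Suppose that $M_1'\cap M_1^\omega$ is diffuse. Then $M_1$ is diffuse, and there is a Haar unitary $u\in M_1'\cap M_1^\omega$. Let $\gamma=\Sigma\sum_jc_jdy_j$ for a cycle for $Gr_1$. By Corollary~\ref{cor:cycle}, every power $u^n$ commutes with $\gamma$. On the other hand, for elementary tensors in the same summand of $\cK$,
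\[
\ip{u^n(a\otimes b)}{(a'\otimes b')u^n}=\ip{u^na}{a'}\ip{b}{b'u^n}\to0\qquad(n\to\infty).
\]
By density, $\|\gamma\|_2^2=\ip{u^n\gamma}{\gamma u^n}\to0$. So $\gamma=0$, and Lemma~\ref{lem:rank} gives a contradiction.

Now let $M_0$ and $M_1$ be II$_1$ factors. We have just shown that $M_1$ is full, and so is its finite index subfactor $M_0$ \cite{pp}. Let $N$ be either of them.

Suppose that $N=N_1\bar\otimes N_2$ with $N_1,N_2$ of type II$_1$. Both are non-amenable, because $N$ is full. By Lemma~\ref{lem:gap}, $E_t\to\mathrm{id}$ uniformly on $\mathcal U(N_1)$ and on $\mathcal U(N_2)$, and therefore on the group $\mathcal U(N_1)\,\mathcal U(N_2)$. This contradicts Lemma~\ref{lem:uniform}.

Finally, the trace-preserving unital completely positive maps $E_N\circ E_t$ converge pointwise to the identity of $N$. If $N$ had property (T), they would converge uniformly on its unit ball \cite{cj}. Since $\|u-E_t(u)\|_2^2=\ip{u-E_NE_t(u)}{u}$, this again contradicts Lemma~\ref{lem:uniform}.
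\end{proof}

In a Jones tower every $M_k$ is an amplification of $M_0$ or $M_1$. We therefore have:

\begin{corollary}
If $\fd(\tau)=\delta^2$, and in particular if $\tau$ has finite free entropy or finite free Fisher information, then every $M_k$ is a full prime II$_1$ factor without property (T).
\end{corollary}

For a self-adjoint tuple, $\delta^\star(X_1,\dots,X_n)=n-\liminf_{t\to0}t\,\Phi^*(X_1+\sqrt tS_1,\dots,X_n+\sqrt tS_n)$, where $S_1,\dots,S_n$ is a standard semicircular family free from the $X_i$ \cite{cs}.

\begin{corollary}\label{cor:scalar}
Let $X_1,\dots,X_n$ be self-adjoint generators of a tracial von Neumann algebra $N$.
\begin{enumerate}
\item[(a)] If $\delta^\star(X_1,\dots,X_n)>1$, then $N'\cap N^\omega$ is not diffuse. If in addition $N$ is a II$_1$ factor, then it is full and prime and does not have property (T).
\item[(b)] If $n\ge2$ and $\chi^*(X_1,\dots,X_n)>-\infty$, then $N$ is a full prime II$_1$ factor without property (T).
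\end{enumerate}
\end{corollary}

\begin{proof}
By freeness, appending zeros to the tuple does not change $\delta^\star$. So we may assume that $n=m^2$ with $m\ge2$. Let $\cP$ be the planar algebra of the inclusion $R\subset R\otimes M_m(\mathbb C)$, which has $\delta=m$. Then $Gr_0$ is the algebra of non-commutative polynomials in $m^2$ self-adjoint variables, and $Gr_k=Gr_0\otimes M_{m^k}(\mathbb C)$. The law of the tuple is a positive bounded $\cP$-trace with $M_0=N$ and $M_1=N\otimes M_m(\mathbb C)$.

The conjugate variables of the perturbed tuple are $t^{-1/2}E_t(S_i)$ \cite{voi5}, so $\fd(\tau)=\delta^\star(X_1,\dots,X_n)$. This proves (a). In (b) we have $\delta^\star=n$, and $X_1$ has no eigenvalues \cite{voi5}. Since $N$ is a factor by \cite{dab}, part (a) applies.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
\emph{The bound in Theorem~\ref{thm:main} is optimal for every $\cP$.} Let $\tau^{sc}$ be the law of $S$, that is, the 2-cabled Voiculescu trace of \cite{cds}. It satisfies $\ip{df}{S}=\ip fX$ for $f\in Gr_1$, so Theorem~\ref{thm:main} applies to it. Let $\tau^0$ be the trace with $T_n=0$ for $n\ge1$, and put $\tau=(1-\lambda)\tau^{sc}+\lambda\tau^0$ with $0<\lambda<1$.

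The algebra $\cM^{sc}$ is diffuse and $B$ is atomic, so $\cM=\cM^{sc}\oplus B$. In particular $M_0=M_0^{sc}\oplus\mathbb C$ is not a factor. Let $z$ be the unit of $\cM^{sc}$. Then
\[
\ip{df}{zSz}=(1-\lambda)\ip{f}{zX}\quad(f\in Gr_1),\qquad\|zSz\|_2^2=(1-\lambda)^2\delta^2 .
\]
The proof of Proposition~\ref{prop:fisher} shows that $\|E_t(zSz)\|_2=O(\sqrt t)$. Hence
\[
\fd(\tau)\ge\delta^2-\|S-zSz\|_2^2=(1-\lambda)^2\delta^2 ,
\]
which tends to $\delta^2$ as $\lambda\to0$.
\end{example}

\begin{example}
\emph{The bound in Theorem~\ref{thm:one} is optimal.} Every generating tuple of the hyperfinite II$_1$ factor has microstates dimension $\delta_0=1$ \cite{jung}, and $\delta_0\le\delta^\star$ \cite{bcg,cs}. By Corollary~\ref{cor:scalar}, every such tuple has $\delta^\star$ exactly equal to $1$.
\end{example}

\begin{example}
\emph{The implications in Proposition~\ref{prop:fisher} are strict.} Take $m^2$ free variables with a common compactly supported non-atomic law $\nu$, regarded as a $\cP$-trace as in Corollary~\ref{cor:scalar}. The dimension is maximal. The entropy is finite only if $\nu$ has finite logarithmic energy, and the Fisher information is finite only if $\nu$ has a density in $L^3$ \cite{voi5}. For the arcsine law the entropy is finite and the Fisher information is not.
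\end{example}

\section{The singly-cabled case}\label{sec:single}

We now let $\cG$ be spanned by boxes of either shading with any number of single strings on top, and we grade it by that number. Write $1_k=1_k^++1_k^-$, according to the shading of the bottom region. The algebra $Gr_k$ is the summand of $1_k\cG1_k$ whose top left corner is unshaded. A trace $\tau$ extends to $\cG$ by using the one-click rotation of $T_n$ for the other shading. \emph{We assume that this extension is positive and bounded.}

Let $Y\in1_1\cG1_0$ be the string running from the top to the left, summed over both shadings, and put $\cup=Y^*Y$. Let $S$ be the marked copy of $Y$, so that $\|S\|_2^2=2\delta$. The graph formed by the edges $g$ is bipartite. It has two connected components, containing $1_0^+$ and $1_0^-$, since every vertex under $1_k$ is adjacent to one under $1_{k-1}$.

With strings in place of cables, \S\ref{sec:noise}, \S\ref{sec:dim} and \S\ref{sec:identity} hold with the same proofs, the maximal dimension now being $2\delta$. In particular, the dimension is maximal if there is a conjugate variable, that is, a vector $\xi\in L^2(\cM)$ with $\ip{dy}{S}=\ip y\xi$ for all $y\in1_1\cG1_0$. This covers the trace of \cite{gjs1}, for which $\xi=Y$, and all positive bounded solutions of the Schwinger--Dyson equation with polynomial potential. For the rest of this section we assume that the dimension is $2\delta$, so that $\Sigma=1$.

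\begin{lemma}\label{lem:Y}
The element $\cup$ has no eigenvalues. Thus $Y$ is injective, and its cokernel projection $q\in1_1\cM1_1$ satisfies $E(S^*qS)=(\delta-1)1_0$.
\end{lemma}

\begin{proof}
For $b\in1_1\cM1_1$ we have $E(S^*bS)=\sum_\pm\Tr(b1_1^\pm)1_0^\pm$. Let $a\le1_0^\pm$ be an eigenprojection of $\cup$ with eigenvalue $\lambda$. By Lemma~\ref{lem:atoms}, $aY^*Sa+aS^*Ya=0$. The two summands involve opposite edges, so they are orthogonal, and $0=\|aY^*Sa\|_2^2=\lambda\Tr(a)^2$.

If $\lambda=0$, apply Lemma~\ref{lem:atoms} to $Y+Y^*$. It gives $0=\|qSa\|_2^2=\Tr(q1_1^\pm)\Tr(a)$, while $\Tr(q1_1^\pm)\ge\delta-1>0$. So $a=0$ in both cases, and $\Tr(q1_1^\pm)=\delta-1$.
\end{proof}

There is no Jones--Wenzl idempotent with which to split a single string. We use an ideal in the symmetric enveloping algebra instead.

Consider boxes with any number of strings on all four sides, multiplied horizontally. Capping the top and the bottom by $\tau$ and closing the side strings gives a trace $\Tr^\boxtimes$, by sphericality. A box $Q$ with one string on the right and $i+j$ strings on the left bends to a vector $Q\#S\in1_i\cK1_j$, and this map is isometric with dense range. As in Lemma~\ref{lem:sym}, the boxes with one string on each side generate a finite von Neumann algebra $\cS$. We have $L^2(\cS)=1_1\cK1_0$, the unit corresponds to $S$, and boxes act on the left by maps $\gamma\mapsto a\,\iota^m(\gamma)\,b$.

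For $Q$ as above, $Q^*Q$ is a positive element of $\cS$, and $\|QQ'\|_2^2=\Tr^\boxtimes(Q^*QQ'Q'^*)$ for boxes $Q'\in\cS$. Therefore right multiplication extends to a normal action of $\cS$ on all of $\cK$. This action is by $\cM$-bimodule maps which commute with $\iota$.

A \emph{natural family of order $k$} is a sequence of unitaries $Z_j\in(1_{j+k}\cM1_{j+k})^\omega$, $j\ge0$, such that $Z_i\,\iota^k(y)=\iota^k(y)Z_j$ for all $y\in1_i\cM1_j$. In this case $(Z_{j+1})_{j\ge0}$ is a natural family of order $k+1$.

\begin{lemma}\label{lem:natural}
Every natural family has $Z_j\in\cB$ for all $j$.
\end{lemma}

\begin{proof}
Let $\cI_{ij}$ be the closed space of those $\gamma\in1_i\cK1_j$ for which $Z_i\,\iota^k(\gamma)=\iota^k(\gamma)Z_j$ holds for all natural families of all orders $k$. These spaces are carried into one another by multiplication by $\cG$ on either side. They are also carried into one another by $\iota$, as one sees by shifting the family, and they are stable under the right action of $\cS$. So $\cI_{10}$ is a closed two-sided ideal of $L^2(\cS)$. It equals $\pi L^2(\cS)$ for a central projection $\pi\in\cS$.

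Let $r\in\cS$ be the right support of $Y\,d\cup\in L^2(\cS)$, and let $\Pi$ be right multiplication by $1-r$ on $\cK$. As $Y$ is injective, $\Pi(d\cup)=0$. Given a natural family of order $k$, apply Corollary~\ref{cor:kill} with
\[
p=1_k+1_{k+1},\qquad y_1=\iota^k(\cup)+\iota^{k+1}(\cup),\qquad y_2=\iota^k(Y),\qquad u=Z_0+Z_1 .
\]
It shows that $\Pi S\in\cI_{10}$, that is, $1-r\le\pi$.

Regard $q$ as a projection in $\cS$. Since $qY\,d\cup=0$, the left support of $Y\,d\cup$ lies under $1-q$. As $\cS$ is finite, $q\precsim1-r$. Hence $q\le\pi$, which means that $qS\in\cI_{10}$.

Multiply the relation $Z_1\iota^k(qS)=\iota^k(qS)Z_0$ on the left by $\iota^k(S^*q)$ and apply $E$. By Lemma~\ref{lem:Y} the right side becomes $(\delta-1)Z_0$. By \eqref{eq:ell} the left side lies in the finite-dimensional algebra $1_k\cB1_k$. So $Z_0\in\cB$, and shifting the family gives $Z_j\in\cB$ for all $j$.
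\end{proof}

\begin{theorem}\label{thm:single}
Assume that the singly-cabled dimension of $\tau$ is $2\delta$; this holds in particular if the singly-cabled conjugate variable exists. Then $M_0'\cap M_k^\omega=P_k$ for all $k$. The $M_k$ are full II$_1$ factors, and $M_0\subset M_1$ has standard invariant $\cP$.
\end{theorem}

\begin{proof}
A central unitary of $\cM$ defines a natural family of order $0$. By Lemma~\ref{lem:natural} it lies in the center of $B$, so it is a function on the vertices of the graph. No $x_g$ vanishes in $\cM$, for otherwise $s_g\in\cM_t$, contrary to $\Sigma=1$. The function is therefore constant on each of the two components. So $\cM$ is a direct sum of two factors, and $1_0$ meets both. In particular each $M_k$ is a factor, which is of type II$_1$ by Lemma~\ref{lem:Y}.

For each $j$ choose finitely many partial isometries $v_i\in1_j\cM1_0$ with $\sum_iv_iv_i^*=1_j$. Let $u\in M_0'\cap M_k^\omega$ be unitary, and extend it by the identity on the other shading. Then
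\[
Z_j=\sum_i\iota^k(v_i)\,u\,\iota^k(v_i)^*
\]
is a natural family of order $k$ with $Z_0=u$. By Lemma~\ref{lem:natural}, $u\in P_k$. It follows that $M_k'\cap M_k^\omega\subset M_k'\cap P_k=\mathbb C$. The tower and its standard invariant are identified as in Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bcg} P. Biane, M. Capitaine and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003).

\bibitem{connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{cj} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

\bibitem{cs} A. Connes and D. Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. 586 (2005).

\bibitem{cds} S. Curran, Y. Dabrowski and D. Shlyakhtenko, \emph{Free analysis and planar algebras}, arXiv:1411.0268.

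\bibitem{dab} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. 258 (2010).

\bibitem{dab2} Y. Dabrowski, \emph{Time reversal of free diffusions I}, arXiv:1402.4774.

\bibitem{di} Y. Dabrowski and A. Ioana, \emph{Unbounded derivations, free dilations, and indecomposability results for II$_1$ factors}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{ge} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998).

\bibitem{gjs1} A. Guionnet, V. Jones and D. Shlyakhtenko, \emph{Random matrices, free probability, planar algebras and subfactors}, Clay Math. Proc. 11 (2010).

\bibitem{gjs2} A. Guionnet, V. Jones and D. Shlyakhtenko, \emph{A semi-finite algebra associated to a subfactor planar algebra}, J. Funct. Anal. 261 (2011).

\bibitem{gjsz} A. Guionnet, V. Jones, D. Shlyakhtenko and P. Zinn-Justin, \emph{Loop models, random matrices and planar algebras}, Comm. Math. Phys. 316 (2012).

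\bibitem{jung} K. Jung, \emph{The free entropy dimension of hyperfinite von Neumann algebras}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{js} K. Jung and D. Shlyakhtenko, \emph{Any generating set of an arbitrary property T von Neumann algebra has free entropy dimension $\le1$}, J. Noncommut. Geom. 1 (2007).

\bibitem{kw} M. Kumar and M. Wirth, \emph{Coarse rigidity in von Neumann algebras via derivations}, arXiv:2609.26496.

\bibitem{lee} Y. Lee, \emph{On conjugate systems with respect to completely positive maps}, arXiv:2412.14336.

\bibitem{msw} T. Mai, R. Speicher and M. Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. 304 (2017).

\bibitem{ms} B. Major and D. Shlyakhtenko, \emph{Establishing strong 1-boundedness via non-microstates free entropy techniques}, arXiv:2510.07558.

\bibitem{nelson} B. Nelson, \emph{Free transport for finite depth subfactor planar algebras}, J. Funct. Anal. 268 (2015).

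\bibitem{oai} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint (2026), github.com/openai/math.

\bibitem{pet} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. 175 (2009).

\bibitem{pp} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{popa} S. Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007).

\bibitem{shl} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem{voi3} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, III}, Geom. Funct. Anal. 6 (1996).

\bibitem{voi5} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. 132 (1998).

\end{thebibliography}

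\end{document}
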